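\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mr}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}

\title[Classification of complexity one spaces]{Classification of Hamiltonian torus actions of complexity one on compact symplectic orbifolds}
\author{Claude}
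\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify effective Hamiltonian actions of an $(n-1)$-dimensional torus on compact, connected symplectic orbifolds of dimension $2n$. No restriction is placed on the singular set, the orbifold structure groups or the reduced spaces. We attach to such an action a painted polytope, prove that it is a complete invariant, and show that every painted polytope occurs. For $n=2$ this removes both hypotheses from the theorem of Godinho, Mwakyoma-Oliveira and Sepe, and gives an explicit list of all Hamiltonian circle actions on compact symplectic four-orbifolds. For manifolds, it extends the classification of Karshon and Tolman to spaces that are not tall.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns effective Hamiltonian actions of a torus $T$ of dimension $n-1 \geq 1$ on compact, connected symplectic orbifolds of dimension $2n$. Such an action, together with its moment map, is a {\bf complexity one space}. With one more circle of symmetry, the classification is due to Delzant \cite{delzant} for manifolds and to Lerman and Tolman \cite{LT} for orbifolds. With one fewer, the problem includes that of classifying closed symplectic four-manifolds.

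There are three global classifications in complexity one.
\begin{itemize}[leftmargin=*]
\item Karshon \cite{karshon}, building on \cite{AH,audin}, treats four dimensional manifolds.
\item Godinho, Mwakyoma-Oliveira and Sepe \cite{GMS} treat four dimensional orbifolds whose singular points are \emph{isolated} and have \emph{cyclic} structure groups. They propose to remove these two hypotheses and, further on, to study tall spaces of higher dimension.
\item Karshon and Tolman \cite{KT1,KT2,KT3} treat manifolds of any dimension that are {\bf tall}, meaning that no reduced space is a point.
\end{itemize}
Tallness excludes basic examples such as the flag manifold of $\C^3$. For manifolds that are not tall there are local uniqueness results \cite{KT1}, a description of the orbit space \cite{KT4}, and recent results on the skeleton \cite{liu}. To our knowledge, they have not been classified in dimension six or higher.

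We remove all of these hypotheses. Let $\Delta$ be the moment polytope, let $\rho$ be the Duistermaat--Heckman function, and set $\Delta_+ = \{\rho>0\}$. Over $\Delta_+$ the orbit space is a product $\Delta_+\times\Sigma$ with a closed surface. We label each orbit there by its {\bf type}, a finite set of lattice vectors that encodes its structure group and slice representation. We call the result the {\bf painted polytope} of the space (Definition \ref{def:painted}).

\begin{mr}\label{mr1}
Two complexity one spaces are isomorphic if and only if their painted polytopes are equivalent.
\end{mr}

By Proposition \ref{prop:painting}, a painted polytope amounts to $\Delta$, $\rho$, the genus of $\Sigma$, a positive integer for each facet that meets $\Delta_+$, and a homotopy class of paintings in the sense of \cite{KT2}. In particular, a space is determined by its part over $\Delta_+$.

The only constraint in the definition of a painted polytope is a local one, given by the short list in Definition \ref{def:datum}. There is no global obstruction.

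\begin{mr}\label{mr2}
Every painted polytope is equivalent to that of a complexity one space.
\end{mr}

For $n\geq 3$ the homotopy-theoretic part of the invariant cannot be avoided, even for tall manifolds \cite{KT3}. For $n=2$ it disappears. What remains is a {\bf chain diagram} (Definition \ref{def:diagram}), which consists essentially of a genus and finitely many concave piecewise linear functions on an interval, with labeled edges.

\begin{mr}\label{mr3}
Isomorphism classes of effective Hamiltonian $S^1$-actions, with moment map, on compact connected symplectic four-orbifolds correspond bijectively to chain diagrams.
\end{mr}

The proof in \cite{GMS} blows up the singular points and appeals to \cite{karshon}. Ours uses none of the three classifications above. Its main step shows that a homeomorphism of orbit spaces that preserves the moment map and the types can be deformed to one that lifts locally to equivariant diffeomorphisms. Near one reduced space, this follows from a rescaling argument and the homotopy type of the homeomorphism groups of surfaces. We prove the local statement with parameters and then pass to the whole polytope by cutting it into slices. A second slicing argument deduces existence from uniqueness. This direct existence theorem replaces the list of minimal spaces in \cite{GMS}.

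Several ingredients come from earlier work. Paintings, the defining monomial of a local model, and the use of the Duistermaat--Heckman function to recover the symplectic form from the orbit space are due to Karshon and Tolman \cite{KT1,KT2,KT3}. Lemma \ref{lem:HS} is a case of a theorem of Haefliger and Salem \cite{HS}. The slicing follows the pattern of Gromov's arguments for flexible sheaves \cite{gromov}. Our local data are modeled on the divisorial polytopes of Ilten and S\"u{\ss} \cite{IS}, and our chains on those of Orlik and Wagreich \cite{OW}.

\subsection*{Structure of the paper}
Section \ref{sec:primer} collects the results that we quote. Section \ref{sec:local} describes a space near an orbit and near a fiber of the moment map. The invariant is introduced in Section \ref{sec:painted}. Section \ref{sec:smoothing} contains the smoothing theorem, and the Main Results are proved in Section \ref{sec:classification}. In Section \ref{sec:final} we discuss toric extensions and proper moment maps.

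\subsection*{Conventions}
We write $T=\ft/\Lambda$, and $\lambda\mapsto\lambda^u$ for the homomorphism $S^1\to T$ given by $u\in\Lambda$. The standard action on $\C$ has moment map $\pi|z|^2$. Orbifolds are effective. A diffeomorphism of orbifolds is a homeomorphism that lifts locally to diffeomorphisms of uniformizing charts; such lifts are unique up to the structure groups. A {\bf fiberwise homeomorphism} of bundles of oriented surfaces covers the identity of the base and preserves the orientations of the fibers.

\section{A primer on Hamiltonian torus actions on orbifolds}\label{sec:primer}

\subsection{Spaces and models}

\begin{definition}
Let $U\subseteq\ft^*$ be open. A {\bf space over $U$} is a $2n$-dimensional symplectic orbifold $(M,\omega)$ with a Hamiltonian $T$-action, effective on each component, whose moment map $\Phi\colon M\to U$ is proper and has connected fibers. An {\bf isomorphism} is an equivariant symplectomorphism that intertwines the moment maps.
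\end{definition}

By \cite{LT}, a complexity one space is a space over $\ft^*$, its moment image is a convex polytope, and $T$ acts freely on a dense open set of non-singular points. We write $Q=M/T$ and $Q_\beta=\Phi^{-1}(\beta)/T$, and we also denote by $\Phi$ the induced map on $Q$.

For a regular value $\beta$, let $\rho(\beta)$ be the symplectic area of $Q_\beta$. We use two standard facts whose proofs apply verbatim to orbifolds. First, if $\theta$ is an invariant $\ft$-valued connection form on $\Phi^{-1}(\beta)$, then $\rho$ is affine near $\beta$ and, up to a universal sign,
\begin{equation}\label{eq:DH}
d\rho(\beta)=\int_{Q_\beta}d\theta
\end{equation}
(see \cite{DH}). This slope lies in $\Lambda$ if the level is a manifold on which $T$ acts freely. Second, the sheaves of basic forms are a fine resolution of $\R$ on $Q$, so basic forms compute $H^*(Q;\R)$.

Let $H\subset\U(V)$ be a closed subgroup of dimension $d$, where $\dim_\C V=d+1$. Let $\Phi_V\colon V\to\fh^*$ be the quadratic moment map, and let $\kappa\colon H\to T$ be a homomorphism with finite kernel $\Gamma$. The associated {\bf model} at $\alpha\in\ft^*$ is the reduction of $T^*T\times V$ by $H$, namely
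\[
Y=T\times_H N,\qquad N=\{(\beta,z)\in\ft^*\times V \mid \kappa^*(\beta-\alpha)=\Phi_V(z)\}.
\]
Its moment map is $\Phi=\beta$, and $Y/T=N/H$. The {\bf central orbit} is that of $(\alpha,0)$, and its structure group is $\Gamma$. A {\bf unitary isomorphism} of models is a unitary map $L\colon V\to V'$ with $LHL^{-1}=H'$ and $\kappa'(LhL^{-1})=\kappa(h)$.

\begin{theorem}[{\cite[Lemma 3.5]{LT}}]
Each orbit in $\Phi^{-1}(\alpha)$ has a neighborhood that is isomorphic to a neighborhood of the central orbit in a model at $\alpha$. The model is unique up to unitary isomorphism.
\end{theorem}

Here $V$ is the uniformized symplectic slice, and $H$ is the extension of the stabilizer by the structure group.

\subsection{Homeomorphisms of surfaces}

\begin{theorem}\label{thm:surfaces}
Let $\Sigma$ be a closed connected oriented surface. Let $\mathcal G$ be the group of orientation-preserving homeomorphisms that fix each of $e$ given points.
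\begin{enumerate}[leftmargin=*]
\item The inclusion of the subgroup of diffeomorphisms into $\mathcal G$ is a weak homotopy equivalence.
\item Let $\Sigma=S^2$, with the points antipodal if $e=2$. For $e=0,1,2,3$, the inclusion into $\mathcal G$ of $\SO(3)$, $\SO(2)$, $\SO(2)$, $\{1\}$ respectively is a weak homotopy equivalence.
\end{enumerate}
\end{theorem}

For $e=0$ this is classical \cite{smale,epstein,EE,hamstrom}. The general case follows by comparing the evaluation fibrations over the configuration space of $e$ points.

\section{Local normal forms}\label{sec:local}

\subsection{The two kinds of models}

\begin{lemma}\label{lem:kinds}
The identity component $H^0$ is a central torus in $H$. In suitable unitary coordinates $z_0,\dots,z_d$, one of the following holds.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $H$ is the kernel of a character $z^\xi=\prod z_j^{\xi_j}$ of the diagonal torus, with $\xi\in\Z^{d+1}\smallsetminus\{0\}$.
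\item $H=\widetilde F\times(S^1)^{d-1}$, where $\widetilde F\subset\U(2)$ is the preimage of a finite non-cyclic subgroup $F\subset\SO(3)=\mathrm{PU}(2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Commutators of $H$ lie in the finite group $\Gamma$, so $H^0$ is central. If $H$ is abelian, it has codimension one in a maximal torus, which gives (a). Otherwise two of the $d+1$ weights of $H^0$ coincide. The weights span $\fh^*$, so no other two coincide. Hence $H\subset\U(2)\times(S^1)^{d-1}$, and by dimension $H^0$ is the center of this group. This gives (b).
\end{proof}

In case (a) the weights of $H^0$ are distinct unless $\xi$ is a permutation of $(k,-k,0,\dots,0)$. In that event $H$ has the form described in (b), with $F$ cyclic of order $|k|$.

A {\bf shear} is a map $(u,\xi)\mapsto(u+\xi\lambda,\xi)$ of $\Lambda\times\Z$, with $\lambda\in\Lambda$. In case (a), extend $\kappa$ to the diagonal torus and write it as $\prod z_j^{u_j}$. The vectors $v_j=(u_j,\xi_j)$ are then determined up to a common shear, and finiteness of $\Gamma$ means that they are linearly independent. Conversely, every independent list with $\xi\neq0$ defines a model. The equation of $N$ says that there is a real number $t$ such that
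\begin{equation}\label{eq:toric}
\pi|z_j|^2=\langle u_j,\beta-\alpha\rangle+\xi_jt\qquad\text{for all } j.
\end{equation}
Thus $Y$ is the toric orbifold, with moment map $(\Phi,t)$, obtained from $T^*(T\times S^1)$ by symplectic cuts along the right-hand sides of \eqref{eq:toric}.

A model, or an orbit with this model, is {\bf tall} if we are in case (a) and the sign of $\xi$ can be chosen so that $\xi\geq0$. Otherwise it is {\bf short}.

\subsection{Tall models}

\begin{definition}
A {\bf type} is a linearly independent set $W\cup A$, with $W\subset\Lambda\times\{0\}$ and $\emptyset\neq A\subset\Lambda\times\Z_{>0}$, taken up to shears. It is {\bf exceptional} unless $A$ is a shear of $E:=\{(0,1)\}$. The type of a tall orbit is the set $\{v_j\}$ of its model, with $\xi\geq 0$.
\end{definition}

Types correspond bijectively to tall models at $\alpha$ up to unitary isomorphism. We set
\[
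C_W=\{\beta\mid\langle u,\beta-\alpha\rangle\geq0\text{ for all }(u,0)\in W\},\qquad
\psi_A(\beta)=\min_{(u,\xi)\in A}\frac{\langle u,\beta-\alpha\rangle}{\xi}.
\]
Let $W(\beta)\subseteq W$ consist of the vectors for which the inequality is an equality, and let $A(\beta)\subseteq A$ consist of those that attain the minimum.

The model of type $W\cup E$ is $X_W\times\C$, where $X_W$ is the toric $T$-orbifold obtained by cutting $T^*T$ along $W$. By \cite{schwarz}, its invariant smooth functions are the smooth functions on $C_W\times\C$. Hence the non-exceptional tall orbits of any space form a manifold with corners.

\begin{lemma}\label{lem:tall}
Let $Y$ be the model of type $W\cup A$ and let $P=z^\xi$. Then $(\Phi,P)\colon Y/T\to C_W\times\C$ is a fiberwise homeomorphism, and a diffeomorphism away from the exceptional orbits. The orbit $(\beta,0)$ has type $W(\beta)\cup A(\beta)$. The other orbits over $\beta$ have type $W(\beta)\cup E$.
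\end{lemma}

\begin{proof}
By \eqref{eq:toric}, the fiber over $\beta\in C_W$ is parametrized by $t\geq-\psi_A(\beta)$ and the conjugate angle $\arg P$, with the boundary circle collapsed. Along it $|P|$ increases from $0$ to $\infty$, with positive derivative where $P\neq0$. So $(\Phi,P)$ is a proper continuous bijection, and a local diffeomorphism where $P\neq 0$.

The model at a point is obtained by keeping the coordinates that vanish there, and adding a trivial summand $\C$ if they all have $\xi_j=0$. This gives the types. At a non-exceptional orbit with $P=0$, exactly one coordinate with $\xi_j>0$ vanishes, and it has $\xi_j=1$. So $P$ is that coordinate times a nonzero factor, and is again a local coordinate on the reduced space.
\end{proof}

\subsection{Local data and short models}

\begin{definition}\label{def:datum}
A {\bf local datum} at $\alpha$ is a list $(c,W,A_1,\dots,A_r)$, where each $W\cup A_i$ represents a type and one of the following holds.
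\begin{enumerate}[leftmargin=3em]
\item[(T)] $c>0$ and $r\geq1$.
\item[(S1)] $c=0$, $r=2$, and the vectors of $W$, of $A_1$ and of $\{(u,-\xi)\mid(u,\xi)\in A_2\}$ together are linearly independent.
\item[(S2)] $c=0$, $r=3$, and $A_i=\{(u_i,n_i)\}$ with $n_i\geq2$ and $\sum1/n_i>1$. Moreover $(\sum u_i/n_i,0)$ is not in the span of $W$.
\end{enumerate}
Its function and its domains are
\[
\rho=c+\sum_i\psi_{A_i},\qquad C=C_W\cap\{\rho\geq0\},\qquad C_+=C_W\cap\{\rho>0\}.
\]
Let $\Sigma$ be a closed connected oriented surface, which must be a sphere if $c=0$, and let $p_1,\dots,p_r\in\Sigma$ be distinct. The {\bf standard labeling} of $C_+\times\Sigma$ gives $(\beta,p_i)$ the type $W(\beta)\cup A_i(\beta)$, and gives every other point over $\beta$ the type $W(\beta)\cup E$.
\end{definition}

\begin{remark}\label{rmk:reference}
Call $\beta_0\in C_+$ a {\bf reference point} if $W(\beta_0)=W$ and $A_i(\beta_0)=A_i$ for all $i$. In case (T), $\alpha$ is one. In the other cases there are reference points arbitrarily close to $\alpha$, by linear independence. They are the points at which $\#W(\beta)+\sum_i(\#A_i(\beta)-1)$ is maximal, so they can be read from the labeling. Moving $\beta$ along the segment toward $\beta_0$ can only enlarge $W(\beta)$ and $A_i(\beta)$.
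\end{remark}

\begin{lemma}\label{lem:short}
Each short model has a local datum of kind (S1) or (S2) with the following properties, and all such data occur.
\begin{enumerate}[leftmargin=*]
\item The map $\Phi$ is proper with image $C$, and the Duistermaat--Heckman function is $\rho$. The fibers of $Y/T$ over $C\smallsetminus C_+$ are points. The rest of $Y/T$ is identified with $C_+\times S^2$, with the standard labeling.
\item Unitary isomorphisms of short models act on $C_+\times S^2$ by M\"obius transformations of the second factor.
\item If two short models have $W=W'$ and $\rho=\rho'$, and each $A_i'$ is a shear of $A_i$, then some unitary isomorphism sends each $p_i$ to $p_i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case (a).} Let $W$ and $A_1$ consist of the $v_j$ with $\xi_j=0$ and $\xi_j>0$ respectively, and let $A_2=\{(u_j,-\xi_j)\mid\xi_j<0\}$. By \eqref{eq:toric}, $t$ ranges over $[-\psi_{A_1},\psi_{A_2}]$. Then (1) follows as in Lemma \ref{lem:tall}, using the coordinate $z^\xi\in\C\cup\{\infty\}$, with $p_1=0$ and $p_2=\infty$. In (3), the equality $\rho=\rho'$ forces the two shears to be opposite. Hence the lists $\{v_j\}$ and $\{v_j'\}$ differ by a single shear and define the same model.

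\emph{Case (b).} The factor $(S^1)^{d-1}$ gives $W$. The orbi-sphere $\C P^1/F$ has three cone points $p_i$. Their orders $n_i$ satisfy $\sum1/n_i>1$, and every such triple occurs. For a line $\ell\subset\C^2$ over $p_i$, the elements of $\widetilde F$ that fix $\ell$ pointwise are the reflections $r_{\ell,\zeta}$ with eigenvalues $1$ and $\zeta$, where $\zeta^{n_i}=1$. These reflections and the center generate $\widetilde F$.

Let $\chi_i$ be the character by which $\widetilde F$ multiplies the product of the linear forms that define the $|F|/n_i$ lines over $p_i$. It has degree $|F|/n_i$ on the center. Moreover, $\chi_i(r_{\ell,\zeta})$ equals $\zeta$ if $\ell$ lies over $p_i$, and equals $1$ otherwise. Choose $u_i\in\Lambda$ such that $\kappa(r_{\ell,\zeta})=\zeta^{u_i}$ for $\ell$ over $p_i$. Then $\kappa\prod\chi_i^{-u_i}$ is trivial on all stabilizers of points of $S^3$, so it defines a principal $T$-bundle over $S^3/\widetilde F=S^2$. Pulling this bundle back to $\C P^1$ shows that the degree of the homomorphism on the center lies in $|F|\Lambda$. After adding an element of $n_1\Lambda$ to $u_1$, we therefore have
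\[
\kappa|_{\widetilde F}=\prod\chi_i^{u_i}.
\]
Conversely, any $u_1,u_2,u_3$ define a homomorphism in this way. Its degree on the center is $u=|F|\sum u_i/n_i$, and $\Gamma$ is finite exactly when $(u,0)$ is not in the span of the independent set $W$.

The equation of $N$ for the first two coordinates is $\pi(|z_0|^2+|z_1|^2)=\langle u,\beta-\alpha\rangle$. So the fiber over $\beta\in C_+$ is $\C P^1/F$, with area $\rho(\beta)$, and $p_i$ has type $W(\beta)\cup\{(u_i,n_i)\}$. This proves (1).

For (3), the M\"obius map $\C P^1/F\to\C P^1/F'$ with $p_i\mapsto p_i'$ lifts to $\C P^1$. The lift conjugates $F$ to $F'$. It is a rotation, because a non-cyclic $F$ preserves only one round metric in the conformal class. Lift it to $\U(2)$. This map intertwines $\kappa$ and $\kappa'$ on the reflections because $u_i\equiv u_i' \bmod n_i$, and on the center because $\rho=\rho'$. Hence it intertwines them everywhere.

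Finally, a unitary isomorphism preserves weight spaces. If the weights are distinct, it multiplies $z^{\xi}$ by a constant of modulus one and possibly inverts it. Otherwise it acts on $\C P^1/F$ through $\U(2)$. This proves (2).
\end{proof}

\subsection{The neighborhood of a fiber}

\begin{proposition}\label{prop:fiber}
Let $M$ be a space and let $\alpha\in\Phi(M)$. There are a local datum at $\alpha$ and a ball $U$ about $\alpha$ over which the following hold. The moment image is $C$, the Duistermaat--Heckman function is $\rho$, the fibers of $Q$ over $C\smallsetminus C_+$ are points, and the rest of $Q$ is $C_+\times\Sigma$ with the standard labeling. Moreover:
\begin{enumerate}[leftmargin=*]
\item if $c=0$, then $M$ is isomorphic over $U$ to a short model;
\item if $c>0$, then the trivialization is smooth away from the exceptional orbits, and near $p_i$ it is given by the map $(\Phi,P_i)$ of the model $Y_i$ at $p_i$.
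\end{enumerate}
Conversely, every local datum, with any surface allowed by Definition \ref{def:datum}, arises in this way.
\end{proposition}

\begin{proof}
A short orbit is isolated in its fiber. So if $Q_\alpha$ contains one, it consists of that orbit, by connectedness. Properness and Lemma \ref{lem:short} then give all the claims for $c=0$.

Otherwise, by Lemma \ref{lem:tall}, $Q_\alpha$ is a closed connected oriented surface $\Sigma$. The set $W$ is constant along it, and it has finitely many exceptional orbits. Let $p_1,\dots,p_r$ include these, with $r\geq1$, and let $W\cup A_i$ be the type of $p_i$. Over a small ball $U$, the charts $(\Phi,P_i)$ and the charts at non-exceptional orbits make $Q$ a manifold with corners, on which $\Phi$ is locally the projection $C_W\times\C\to C_W$. Choose an Ehresmann connection that is the product connection near each $p_i$. After shrinking $U$, parallel transport along rays from $\alpha$ gives the trivialization.

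It remains to compute $\rho$. Let $t_i$ be the function of \eqref{eq:toric} on $Y_i$. Take $\varepsilon$ small, and shrink $U$ so that $|\psi_{A_i}|<\varepsilon$. Over $U$, the set $\{\varepsilon<t_i<2\varepsilon\}$ is the product of $X_W$ and an annulus. So we may replace each $\{t_i<2\varepsilon\}$ by the product of $X_W$ and a disc of area $2\varepsilon$. This subtracts $\sum\psi_{A_i}$ from the Duistermaat--Heckman function and leaves no exceptional orbits. By \eqref{eq:DH}, the new function is affine with slope in $\Lambda$, and its value $c$ at $\alpha$ is positive. A shear of $A_1$ absorbs the slope.

For the converse, start from $X_W\times\Sigma$, where $\Sigma$ has area $c$, and perform the inverse replacement.
\end{proof}

In particular, $\rho$ extends continuously to the moment image, and $Q_\beta$ is a point exactly when $\rho(\beta)=0$.

\section{The painted polytope of a complexity one space}\label{sec:painted}

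\begin{definition}\label{def:painted}
A {\bf painted polytope} consists of
\begin{itemize}[leftmargin=*]
\item a convex polytope $\Delta\subset\ft^*$ and a function $\rho\colon\Delta\to[0,\infty)$,
\item a closed connected oriented surface $\Sigma$, and
\item a labeling $\tau$ of the points of $\Delta_+\times\Sigma$ by types, where $\Delta_+=\{\rho>0\}$,
\end{itemize}
subject to the following condition. Over a neighborhood of each $\alpha\in\Delta$, the pair $(\Delta,\rho)$ agrees with the pair $(C,\rho)$ of a local datum at $\alpha$, and a fiberwise homeomorphism carries $\tau$ to the standard labeling.

Two painted polytopes are {\bf equivalent} if they have the same $\Delta$ and $\rho$, and a fiberwise homeomorphism $\Delta_+\times\Sigma\to\Delta_+\times\Sigma'$ carries $\tau$ to $\tau'$.
\end{definition}

The function $\rho$ is locally concave, hence concave. So $\Delta_+$ is convex and contains the interior of $\Delta$. The same holds for any space with convex moment image. By Proposition \ref{prop:fiber}, the part $Q_+$ of $Q$ over $\Delta_+$ is a bundle of oriented surfaces over a convex set, so it is trivial. Thus a complexity one space has a painted polytope. Its equivalence class is an isomorphism invariant.

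We now express equivalence in the terms of \cite{KT2}. The sets $W$ amount to a positive integer {\bf label} on each facet that meets $\Delta_+$, namely the ratio of the corresponding vector to the primitive inward normal. The {\bf skeleton} is the closed set $S\subset\Delta_+\times\Sigma$ of points of exceptional type, labeled by $\tau$. The projection $\varpi\colon S\to\Delta_+$ is proper and locally injective. A {\bf painting} is a continuous map $S\to\Sigma$ that is injective on each fiber of $\varpi$. The second projection $\phi\colon S\to\Sigma$ is one.

\begin{proposition}\label{prop:painting}
\leavevmode
\begin{enumerate}[leftmargin=*]
\item Two painted polytopes with the same $\Delta$, $\rho$ and facet labels are equivalent if and only if the following holds. There are a type-preserving homeomorphism $j\colon S\to S'$ over $\Delta_+$ and an orientation-preserving homeomorphism $k\colon\Sigma\to\Sigma'$ such that $k\circ\phi$ and $\phi'\circ j$ are homotopic through paintings.
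\item Replacing $\phi$ by any other painting $S\to\Sigma$ gives a painted polytope.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\phi_s$ be a homotopy of paintings over an open subset of $\Delta_+$. We claim that a fiberwise homeomorphism carries $\phi_0$ to $\phi_1$. The distance between $\phi_s(x)$ and $\phi_s(y)$, for $x\neq y$ in one fiber, is bounded below locally on the base. So we can mollify in $s$, keeping the ends fixed and using a width that depends continuously on $\varpi(x)$. We may thus assume that $\partial_s\phi_s(x)$ exists and is continuous.

We seek smooth vector fields $Z_{\beta,s}$ on $\Sigma$, continuous in $(\beta,s)$, such that
\[
Z_{\varpi(x),s}(\phi_s(x))=\partial_s\phi_s(x)\qquad\text{for all }x\in S.
\]
Locally in $(\beta,s)$ they exist: on each sheet of $S$, extend the coordinates of the velocity by Tietze's theorem and multiply by a bump function on $\Sigma$. The condition is affine, so a partition of unity gives a global solution. Its flow proves the claim, and hence the ``if'' part of (1). For the converse, view an equivalence as a map from $\Delta_+$ to the space of homeomorphisms $\Sigma\to\Sigma'$, and contract $\Delta_+$.

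For (2), work over a ball on which $\tau$ is standard. By Remark \ref{rmk:reference}, the linear contraction to a reference point lifts to $S$ and is injective on fibers. So any painting is homotopic there to one that takes distinct constant values on the sheets. The claim then makes the new labeling standard.
\end{proof}

\section{Smoothing maps between orbit spaces}\label{sec:smoothing}

\subsection{Linearization}
A {\bf $\Phi$-diffeomorphism} is an equivariant, orientation-preserving diffeomorphism that intertwines the moment maps. For a model, write $V=V_0\oplus V_1$, where $V_0$ is the subspace fixed by $H^0$. Since the weights span $\fh^*$, we have $\dim_\C V_0\leq1$. The dilations
\[
\delta_s(\beta,z)=(\alpha+s^2(\beta-\alpha),sz)
\]
act on $N$ and on $Y/T$.

\begin{lemma}\label{lem:linear}
Let $\tilde f$ be the germ of a $\Phi$-diffeomorphism $Y\to Y'$ that takes the central orbit to the central orbit. Let $f$ be the induced germ on orbit spaces.
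\begin{enumerate}[leftmargin=*]
\item After multiplication by a smooth invariant $T$-valued function, $\tilde f$ is induced by a germ of diffeomorphism $g\colon N\to N'$.
\item The maps $g_s=\delta_s^{-1}g\delta_s$ extend smoothly to $s=0$, and $g_0(\beta,z)=(\beta,Lz)$. The real linear isomorphism $L$ conjugates $(H,\kappa)$ to $(H',\kappa')$. It is symplectic on $V_1$ and preserves the orientation of $V_0$.
\item Let $|L|=(L^{\mathsf T}L)^{1/2}$. The maps $L|L|^{-s}$ induce $\Phi$-diffeomorphisms, and $L|L|^{-1}$ is a unitary isomorphism.
\end{enumerate}
On orbit spaces, the resulting path from $f$ to a unitary isomorphism depends only on $f$. It depends smoothly on parameters if $\tilde f$ does.
\end{lemma}

\begin{proof}
The two stabilizers agree, so $\kappa(H)=\kappa'(H')$ and we may identify $\fh$ with $\fh'$. Both models fiber over $T/\kappa(H)$, with fibers $N/\Gamma$ and $N'/\Gamma'$. The failure of $\tilde f$ to commute with these projections is an invariant function with values in $T/\kappa(H)$. Near the central orbit this function lifts to $T$. After dividing by the lift, $\tilde f$ restricts to a diffeomorphism $N/\Gamma\to N'/\Gamma'$, which lifts to $g$. This proves (1).

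For $h\in H$, the germ $ghg^{-1}$ covers the action of $\kappa(h)$ on $N'/\Gamma'$. So it is an element of $H'$ with the same image in $T$. A splitting of $\ft^*\to\fh^*$ identifies $N$ with the product of $V$ and the annihilator of $\fh$, and similarly for $N'$. In these coordinates $g(z,\nu)=(G(z,\nu),\nu)$, with $G(0,0)=0$. Hence
\[
g_s(z,\nu)=\big(s^{-1}G(sz,s^2\nu),\nu\big)
\]
is smooth at $s=0$, and $L=\partial_zG(0,0)$. In the limit, $L$ conjugates $(H,\kappa)$ to $(H',\kappa')$, preserves orientation, and satisfies $\Phi_{V'}\circ L=\Phi_V$. In particular it commutes with $\fh$. Polarizing gives
\[
\omega'(LXz,Lw)=\omega(Xz,w)\qquad\text{for all }X\in\fh.
\]
A generic $X$ is invertible on $V_1$, so $L$ is symplectic there. It therefore preserves the orientation of $V_0$. This proves (2).

The form $|Lz|^2$ is $H$-invariant, so $|L|$ commutes with $H$. On $V_1$ the powers of $|L|$ are symplectic, so they preserve $\Phi_V$. The orthogonal map $L|L|^{-1}$ is symplectic on both summands, hence unitary. This proves (3).

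Finally, the first half of the path is $\delta_s^{-1}f\delta_s$. Its endpoint determines the invariant function $|Lz|^2$, and hence determines $|L|$ and the second half.
\end{proof}

Applying the lemma at every orbit shows that $\Phi$-diffeomorphisms preserve types. The next lemma is due to Haefliger and Salem \cite{HS}; we include a proof for our models.

\begin{lemma}\label{lem:HS}
A $\Phi$-diffeomorphism of an invariant open set that preserves every orbit has the form $x\mapsto\gamma(x)\cdot x$, for a unique smooth invariant function $\gamma$ with values in $T$.
\end{lemma}

\begin{proof}
Uniqueness and invariance follow from the density of the free orbits, so we may work in a model. The maps $g_s$ of Lemma \ref{lem:linear} preserve every $H$-orbit. In particular $L$ is orthogonal. Pick $z\in V$ with trivial stabilizer, and $h\in H$ with $h^{-1}Lz=z$. Then $h^{-1}L$ fixes $\fh\cdot z$, because it commutes with $H^0$. It also fixes a small normal slice at $z$, because that slice meets each orbit at most once. So $L=h$.

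The vector field $Z_s$ that generates $g_s$ is tangent to the orbits. On each block $\C$ or $\C^2$ of Lemma \ref{lem:kinds}, it is therefore pointwise a real multiple of $iz$. By Hadamard's lemma the multiples are smooth functions. Thus $Z_s(x)=a_s(x)\cdot x$ with $a_s$ smooth. The values of $a_s$ lie in $\fh$, because they do so on a dense set. Integrating gives
\[
g(x)=\exp\Big(\int_0^1a_s(g_s(x))\,ds\Big)L\,x,
\]
and we apply $\kappa$.
\end{proof}

\subsection{The smoothing theorem}
Let $M$ and $M'$ be spaces over the same open set, with the same moment image $\Delta$ and the same function $\rho$.

\begin{definition}
An {\bf admissible map} is a homeomorphism $Q\to Q'$ over $\Delta$ that restricts to a type-preserving fiberwise homeomorphism $Q_+\to Q_+'$. A {\bf family} is a continuous map $B\times Q\to Q'$ consisting of admissible maps, where $B$ is a compact manifold with corners. It is {\bf smooth} if, locally on $B\times Q$, it is induced by $\Phi$-diffeomorphisms that depend smoothly on $b\in B$. Homotopies are always taken through admissible maps.
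\end{definition}

We use two simple observations. First, a type-preserving fiberwise homeomorphism $Q_+\to Q_+'$ extends uniquely to an admissible map, because $\Phi$ is proper and the remaining fibers are points. Second, a parameter may be replaced by a function of the moment map. That is, if $f^r$ is a family depending on an extra parameter $r$ and $\chi$ is a smooth function, then
\begin{equation}\label{eq:subst}
q\longmapsto f^{\chi(\Phi(q))}(q)
\end{equation}
is again a family. It is smooth if $f^r$ is, since the same formula applies to local lifts and to their inverses.

\begin{theorem}\label{thm:smoothing}
Let $K\subseteq\Delta$ be compact and let $B_0\subseteq B$ be closed. Let $f$ be a family, defined over a neighborhood of $K$, that is smooth for $b$ near $B_0$. Then, over a smaller neighborhood of $K$, it is homotopic to a smooth family by a homotopy that is stationary for $b$ near $B_0$.
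\end{theorem}

\begin{proof}[Proof when $K=\{\alpha\}$]
Apply Proposition \ref{prop:fiber} to both spaces over a small ball $U$. We say that we are in the tall case if $\rho(\alpha)>0$, and in the short case otherwise. Since an admissible map exists, the two local data have the same reference points and the same $W$. Fix a reference point $\beta_0\in U$. In the tall case take $\beta_0=\alpha$, and use the same model for all orbits of one type.

Let $\cH$ be the space of homeomorphisms $\Sigma\to\Sigma'$ that preserve the orientation and the types over $\beta_0$. A family is given by homeomorphisms $f_{b,\beta}\colon\Sigma\to\Sigma'$, for $\beta\in C_+\cap U$. If $p_i$ is exceptional over $\beta_0$, then $f_{b,\beta_0}(p_i)$ is a point $p_k'$ such that $A_k'$ is a shear of $A_i$. By Remark \ref{rmk:reference} and continuity along segments, $f_{b,\beta}(p_i)=p_k'$ whenever $(\beta,p_i)$ is exceptional. Conversely, these conditions imply admissibility. Hence
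\begin{equation}\label{eq:contract}
f^s_{b,\beta}=f_{b,(1-s)\beta+s\beta_0}
\end{equation}
is a homotopy from $f$ to a family that is independent of $\beta$. The latter is the same as a map $B\to\cH$.

We define a subset $\cR\subset\cH$ of {\bf rigid} maps. In the short case it consists of the maps induced by unitary isomorphisms; see Lemma \ref{lem:short}(2). In the tall case it consists of the diffeomorphisms that are rotations near each exceptional point, in the coordinates $P_i$. In families, we require these neighborhoods to be uniform.

A smooth family of rigid maps is a smooth family of admissible maps. In the tall case this remains true if the rigid maps also depend smoothly on $\beta$. Indeed, near a non-exceptional orbit the map lifts to $X_W\times\C$. Near an exceptional one, rotation by $\vartheta(b,\beta)$ lifts to multiplication of some $z_j$ with $\xi_j>0$ by $e^{i\vartheta/\xi_j}$.

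\smallskip
\noindent{\bf Claim 1.} \emph{After shrinking $U$, every smooth family is smoothly homotopic to a smooth family in $\cR$.}

In the short case, the path of Lemma \ref{lem:linear} is defined over all of $U$ and proves the claim.

In the tall case, the lemma gives a path of germs $f^s_b$ at each exceptional $p_i$, starting at $f_b$. The weights of a tall model are distinct, so the final unitary map is diagonal and rotates $P_i$. Consider the germs $f_b^{-1}f_b^s$. Locally in $(b,s)$ they lift to $\Phi$-diffeomorphisms. The generators of these lifts are invariant vector fields that annihilate $\Phi$ and are tangent to the central orbit. They all act in the same way on invariant functions.

Combine the generators by a partition of unity in $(b,s)$, and multiply by an invariant bump function equal to one near the central orbit. The resulting flow consists of $\Phi$-diffeomorphisms of $M$ and induces $f_b^{-1}f_b^s$ near $p_i$. Compose $f_b$ with these flows and shrink $U$. Now each $f_{b,\beta}$ is rigid and depends smoothly on $(b,\beta)$. So \eqref{eq:contract} is a smooth homotopy, and the claim follows.

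\smallskip
\noindent{\bf Claim 2.} \emph{A map $B\to\cH$ that is a smooth family in $\cR$ near a closed subset is homotopic to a smooth family in $\cR$, by a homotopy that is stationary near that subset.}

In the tall case, Theorem \ref{thm:surfaces}(1) and smooth approximation give a smooth family of diffeomorphisms. Near each exceptional point we then apply the procedure of Claim 1 to the surface itself: dilate, take the polar decomposition, and cut off the generating vector field. If the cut-off has small enough support, nothing changes near the given subset.

In the short case, let $e\leq3$ be the number of exceptional points over $\beta_0$. It equals three exactly in case (S2). By Lemma \ref{lem:short}(3), every type-preserving bijection between the exceptional points of $\Sigma$ and $\Sigma'$ is induced by an element of $\cR$. Here, in case (S1), we may exchange $A_1'$ and $A_2'$ by changing the sign of $\xi'$, and the non-exceptional $A_i$ are all shears of $E$.

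The unitary automorphisms that fix each exceptional point induce the following groups on $S^2$.
\begin{itemize}[leftmargin=*]
\item If $e=0$, then $\xi=(1,-1,0,\dots,0)$ and the group is $\SO(3)$.
\item If $e=1$ or $e=2$, they are diagonal and the group is $\SO(2)$.
\item If $e=3$, the group is trivial, by Lemma \ref{lem:short}(2).
\end{itemize}
By Theorem \ref{thm:surfaces}(2), the inclusion of the compact manifold $\cR$ into $\cH$ is a weak homotopy equivalence. Smooth approximation gives the claim.

\smallskip
To conclude, choose a smooth function $\sigma\geq0$ on $B$ that vanishes on $B_0$, such that $f$ is smooth near $\{\sigma\leq4\}$ and such that $2$ and $4$ are regular values on every face. Apply Claim 1 over $\{\sigma\leq4\}$ and cut off its homotopy by a function of $\sigma$. This changes $f$ only over $\{1<\sigma<4\}$, keeps it smooth there, and makes it a smooth family in $\cR$ over $\{2\leq\sigma\leq3\}$. Over $\{\sigma\geq2\}$, apply \eqref{eq:contract} and then Claim 2. Both homotopies are stationary near $\{\sigma=2\}$, and the result is smooth on all of $B$.
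\end{proof}

\begin{proof}[Proof in general]
We use induction on the dimension of the affine span of $K$, for all $(B,B_0)$ at once. Let $\ell$ be a linear function that is not constant on this span. The theorem holds for each slice $K\cap\ell^{-1}(c)$, and a homotopy defined near a slice is defined near a thin slab about it. By compactness, there are $c_0<\dots<c_m$ and homotopies $f_i^s$ as in the statement, defined near the slabs $K\cap\ell^{-1}[c_{i-1},c_i]$, which cover $K$. We may take the $f_i^s$ to be constant in $s$ near $s=1$.

Near the slice $K\cap\ell^{-1}(c_i)$, define a family with parameter space $B\times[-1,1]$ by
\[
k^r=f_i^{-r}\quad\text{for }r\leq0,\qquad k^r=f_{i+1}^r\quad\text{for }r\geq0.
\]
It is smooth near $(B_0\times[-1,1])\cup(B\times\{\pm1\})$. By induction there is a homotopy $k^{r,s}$, stationary near this set, from $k^{r,0}=k^r$ to a smooth family $k^{r,1}$. Set
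\[
\hat k^{r,s}=k^{2sr,0}\quad\text{for }s\leq\tfrac12,\qquad \hat k^{r,s}=k^{r,2s-1}\quad\text{for }s\geq\tfrac12.
\]
Then $\hat k^{r,0}=f$, and $\hat k^{r,1}$ is smooth in $(b,r)$. For $r=-1$ and $r=1$, the path $s\mapsto\hat k^{r,s}$ is $f_i$ and $f_{i+1}$ respectively, traversed at double speed and followed by a constant path. Reparametrize all the $f_i$ in this way.

Now substitute $r=\chi(\ell\circ\Phi)$ as in \eqref{eq:subst}, where $\chi$ passes from $-1$ to $1$ in a short interval about $c_i$. This joins the homotopies $f_i$ into one homotopy over a neighborhood of $K$. It ends at a smooth family and is stationary for $b$ near $B_0$.
\end{proof}

\section{Classification of complexity one spaces}\label{sec:classification}

\subsection{Uniqueness}
The next argument follows the scheme of \cite{KT1}.

\begin{theorem}\label{thm:lift}
Let $M$ and $M'$ be spaces over $U$ with the same convex moment image $\Delta$ and the same function $\rho$. Every smooth admissible map $f\colon Q\to Q'$ is homotopic to one induced by an isomorphism.
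\end{theorem}

\begin{proof}
Fix a regular value $\beta$ in the interior of $\Delta$. We first show that
\begin{equation}\label{eq:inj}
H^2(Q;G)\longrightarrow H^2(Q_\beta;G)\quad\text{is injective for }G=\Lambda\text{ and }G=\R.
\end{equation}
If $\Delta_+=\Delta$, then $Q\cong\Delta\times\Sigma$ and this is clear. Otherwise $\Sigma$ is a sphere, and we use the Leray spectral sequence of the proper map $Q\to\Delta$. The sheaf $R^0$ is constant and $R^1=0$. The sheaf $R^2$ is constant on the connected dense set $\Delta_+$ and has zero stalks elsewhere, so it has no nonzero global section. Hence $H^2(Q;G)=0$.

Choose local lifts $\tilde f_j$ of $f$. By Lemma \ref{lem:HS}, the maps $\tilde f_k^{-1}\tilde f_j$ define a cocycle $\gamma_{jk}$ in the sheaf on $Q$ of smooth invariant $T$-valued functions. The corresponding sheaf of $\ft$-valued functions is fine. So the exponential sequence identifies the class of the cocycle with an element $o\in H^2(Q;\Lambda)$.

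Let $\theta$ and $\theta'$ be connection forms on the two levels over $\beta$. The forms $\tilde f_j^*\theta'-\theta$ are basic. Their differences are $\gamma_{jk}^{-1}d\gamma_{jk}$, and their common differential is $f^*d\theta'-d\theta$. So, up to sign, the value of $o$ on $Q_\beta$ is $\int d\theta'-\int d\theta$. This vanishes by \eqref{eq:DH}, and then $o=0$ by \eqref{eq:inj}. Therefore the local lifts can be corrected so that they glue to a $\Phi$-diffeomorphism $\tilde f\colon M\to M'$ that induces $f$.

The forms $\omega_s=(1-s)\omega+s\tilde f^*\omega'$ are closed and invariant, and all have moment map $\Phi$. We claim that they are non-degenerate. At a point of a uniformizing chart, the moment map equation shows that the kernel of $\omega_s$ lies in $\ker d\Phi$ and meets the tangent space of the orbit trivially. So it suffices to check the claim on the quotient of these two spaces, which is $V=V_0\oplus V_1$. By Lemma \ref{lem:linear}(2), the forms $\omega_0$ and $\omega_1$ agree on $V_1$, have the same sign on $V_0$, and make the two summands orthogonal. Since $\dim_\R V_0\leq2$, the claim follows.

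The form $\omega_1-\omega_0$ is basic and closed. Its integral over $Q_\beta$ is zero, since both spaces have the same $\rho$. By \eqref{eq:inj} it equals $d\eta$ for a basic one-form $\eta$. The vector field defined by $\iota_{Z_s}\omega_s=-\eta$ is invariant, and it annihilates $\Phi$ because $\eta$ is basic. By properness its flow $\varphi_s$ exists for $s\in[0,1]$, and $\varphi_s^*\omega_s=\omega$. Thus $\tilde f\circ\varphi_s$ is a path of $\Phi$-diffeomorphisms that ends at an isomorphism.
\end{proof}

Applying Theorem \ref{thm:smoothing} and then shrinking to a convex neighborhood, we obtain the following.

\begin{corollary}\label{cor:unique}
Let $M$ and $M'$ have the same moment image and the same $\rho$, and suppose that this image agrees with a convex set near a compact convex subset $K$. Over a small neighborhood of $K$, every admissible map is homotopic to one induced by an isomorphism.
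\end{corollary}

\begin{proof}[Proof of Main Result \ref{mr1}]
Isomorphic spaces have equivalent painted polytopes. Conversely, an equivalence of painted polytopes extends to an admissible map, and we apply Corollary \ref{cor:unique} with $K=\Delta$.
\end{proof}

\subsection{Existence}
Fix a painted polytope $(\Delta,\rho,\Sigma,\tau)$. A {\bf realization} near a compact set $K\subseteq\Delta$ is a space over a neighborhood $U$ of $K$, with moment image $\Delta\cap U$ and Duistermaat--Heckman function $\rho$, together with a {\bf marking}. The latter is a fiberwise homeomorphism
\[
\mu\colon Q_+\to(\Delta_+\cap U)\times\Sigma
\]
that carries the types to $\tau$.

\begin{theorem}\label{thm:exist}
There is a realization near every compact convex set $K\subseteq\Delta$.
\end{theorem}

\begin{proof}
We use induction on $\dim K$. For a point, this is the last assertion of Proposition \ref{prop:fiber}. In general, choose $\ell$ as in the proof of Theorem \ref{thm:smoothing}. The slices of $K$ are convex and have smaller dimension. By induction and compactness, there are realizations $(M_i,\mu_i)$ near slabs $K\cap\ell^{-1}[c_{i-1},c_i]$ that cover $K$.

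Near the slice $K\cap\ell^{-1}(c_i)$, Corollary \ref{cor:unique} gives a homotopy $f_i^s$ from $\mu_{i+1}^{-1}\mu_i$ to a map induced by an isomorphism $\tilde f_i$. Choose a thin neighborhood $U$ of $K$ and a small $\varepsilon>0$. Restrict $M_i$ to
\[
U\cap\ell^{-1}(c_{i-1}-\varepsilon,\,c_i+\varepsilon),
\]
and glue consecutive pieces by the $\tilde f_i$. There are no triple overlaps, so there is no cocycle condition. The pieces are glued along full preimages of open subsets of $U$. Hence the result is Hausdorff, and its moment map to $U$ is proper with connected fibers.

On the $i$-th overlap, use the marking $\mu_{i+1}\circ f_i^{\chi(\ell\circ\Phi)}$, where $\chi$ passes from $0$ to $1$ near $c_i$. It agrees with $\mu_i$ on one side and, under the gluing, with $\mu_{i+1}$ on the other.
\end{proof}

\begin{proof}[Proof of Main Result \ref{mr2}]
Take $K=\Delta$. The realization is compact because its moment map is proper. It is connected because $\Delta$ and the fibers are.
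\end{proof}

\begin{remark}
In case (a) of Lemma \ref{lem:kinds}, the group $\Gamma$ is trivial exactly when the $v_j$ are part of a basis of $\Lambda\times\Z$. In case (b) it is never trivial, since it contains the commutators of $H$. So a space is a manifold exactly when (S2) does not occur, and all types and all lists in (S1) are parts of bases. Restricting Main Results \ref{mr1} and \ref{mr2} to these painted polytopes classifies all compact complexity one manifolds.
\end{remark}

\subsection{Dimension four}
Now let $T=S^1$, so that $\Lambda=\Z$ and $\Delta=[a,b]$.

\begin{definition}\label{def:diagram}
A {\bf chain} on $[a,b]$ is a subdivision into $k\geq1$ edges, labeled from left to right by $(u_j,\xi_j)\in\Z\times\Z_{>0}$, up to a common shear. We require that
\begin{itemize}[leftmargin=*]
\item $u_1/\xi_1>\dots>u_k/\xi_k$, and
\item $\xi_j\geq2$, except possibly when $k\geq2$ and $j\in\{1,k\}$.
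\end{itemize}
Let $\psi$ denote a continuous function with slope $u_j/\xi_j$ on the $j$-th edge.

A {\bf chain diagram} consists of an integer $g\geq0$, an interval $[a,b]$ with $a<b$, a finite multiset of chains on it, and a function $\rho$ on $[a,b]$. We require that $\rho>0$ on $(a,b)$ and that $\rho-\sum_i\psi_i$ be affine with integer slope. At each end $x\in\{a,b\}$, one of the following must hold:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\rho(x)>0$, and the diagram includes a positive integer $m_x$;
\item $\rho(x)=0$, $g=0$, and $\sum_i(1-1/\xi_{i,x})<2$, where $\xi_{i,x}$ is the second label of the edge of the $i$-th chain at $x$.
\end{enumerate}
\end{definition}

\begin{proof}[Proof of Main Result \ref{mr3}]
By Main Results \ref{mr1} and \ref{mr2}, it suffices to match painted polytopes with chain diagrams. A type has at most two vectors. So, at an interior point, a local datum has $W=\emptyset$ and each $A_i$ has one or two vectors. At an end $x$ the $A_i$ are singletons. There $W=\{(\pm m_x,0)\}$ if $\rho(x)>0$, and $W=\emptyset$ otherwise.

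Given a painted polytope, cover $\Delta_+$ by finitely many consecutive intervals, over each of which $\tau$ is standard in some trivialization. Compose these trivializations successively with constant homeomorphisms of $\Sigma$, so that they agree at the common endpoints. The skeleton then has finitely many components, each of the form $I\times\{p\}$ with $I$ a closed, possibly degenerate, interval in $\Delta_+$. Components with the same $p$ have disjoint intervals. We can move one of them to a nearby point by an isotopy of $\Sigma$, cut off by a function of $\beta$. So we may take the points $p$ to be distinct. The orientation-preserving homeomorphisms of $\Sigma$ act transitively on tuples of distinct points. Hence the equivalence class depends only on $g$, $\rho$, the $m_x$ and the labeled components.

A shear is determined by its effect on one vector with $\xi>0$. So the types along a component fit together into one sequence of vectors with decreasing slopes, unique up to a shear. If the component stops at an interior point, the outer vector has $\xi=1$, and we extend that edge to the end of $[a,b]$. This gives a chain. The formula for $\rho$ in Definition \ref{def:datum} shows that $\rho-\sum\psi_i$ is locally, hence globally, affine with integer slope. The inequality in (ii) says exactly that at most two of the $\xi_{i,x}$ exceed one, or that three do and their reciprocals have sum greater than one. These are cases (S1) and (S2).

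Conversely, given a chain diagram, place its chains at distinct points of a surface of genus $g$. At $\alpha\in[a,b]$, let $A_i$ consist of the labels of the edges of the $i$-th chain that contain $\alpha$. Discard the non-exceptional $A_i$. Add copies of $E$ if needed, so that $r\geq1$, and $r\geq2$ when $\rho(\alpha)=0$. Shear $A_1$ to absorb the integer slope. When $\rho(\alpha)=0$, the independence condition in (S1) or (S2) says that $\rho$ has nonzero slope at $\alpha$, which holds. So we obtain a local datum at every $\alpha$, and hence a painted polytope. The two constructions are inverse to each other.
\end{proof}

\begin{remark}
The models show how to read the geometry from the diagram.
\begin{itemize}[leftmargin=*]
\item An edge $(u,\xi)$ with $\xi\geq2$ is an invariant orbi-sphere. Its generic points have structure group of order $\gcd(u,\xi)$ and stabilizer of order $\xi/\gcd(u,\xi)$.
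\item A break point is a fixed point whose structure group has order $u_j\xi_{j+1}-u_{j+1}\xi_j$.
\item An end of kind (i) is a fixed orbi-surface of genus $g$ and area $\rho(x)$, with generic structure group $\Z_{m_x}$.
\item An end of kind (ii) is an isolated extremum. Its structure group is non-abelian exactly when three of the $\xi_{i,x}$ exceed one. Its order is then $|F|^2|\rho'(x)|$.
\end{itemize}
The spaces of \cite{GMS} are thus those for which all labels are primitive, all $m_x$ equal one, and no isolated extremum meets three edges with $\xi\geq2$.
\end{remark}

\begin{example}
On $[0,30]$, take $g=0$ and the one-edge chains $(1,2)$, $(1,3)$ and $(1,5)$. Add a fourth chain, with labels $(-1,1)$ and $(-2,1)$, that breaks at $29$. Let $\rho$ vanish at the ends, with slopes $1/30$ and $-29/30$. The corresponding space has three fixed points. The middle one is non-singular. The other two have non-abelian structure groups, of orders $120$ and $3480$. \hfill$\Diamond$
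\end{example}

\section{Final remarks}\label{sec:final}

\subsection{Toric extensions in dimension four}
The following criterion extends \cite[Proposition 5.21]{karshon} to orbifolds. It also accounts for the non-extendable examples in \cite{GMS}.

\begin{theorem}
An effective Hamiltonian circle action on a compact connected symplectic four-orbifold extends to a toric action if and only if $g=0$ and each reduced space contains at most two exceptional orbits.
\end{theorem}

\begin{proof}
If the action extends, each reduced surface is a toric orbi-sphere, and only its poles can be exceptional.

Conversely, suppose that no three components of the skeleton lie over a common point. Their intervals can then be divided into two classes, each consisting of pairwise disjoint intervals. In each class, add the functions $\psi_i$. This gives concave functions $\Psi_1$ and $\Psi_2$. Their edges inherit labels $(u,\xi)$, with $\xi=1$ outside those intervals. After adding an affine function with integer slope, we have $\Psi_1+\Psi_2=\rho$.

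Consider the polygon $\{(\beta,t)\mid-\Psi_1(\beta)\leq t\leq\Psi_2(\beta)\}$. Label its non-vertical edges by $\gcd(u,\xi)$ and its vertical edges by $m_x$. By \cite{LT} it is the labeled polygon of a symplectic toric orbifold. By \eqref{eq:toric}, the first circle acts on this orbifold with the given chain diagram. Now apply Main Result \ref{mr3}.
\end{proof}

\subsection{Proper moment maps}
The classification in \cite{KT2,KT3} allows non-compact spaces, and so does ours. Fix a convex open set $U\subseteq\ft^*$. Consider connected $2n$-orbifolds with an effective Hamiltonian $T$-action whose moment map is proper as a map to $U$. By \cite[Theorem 4.3]{LMTW}, their fibers are connected and their moment images are convex.

\begin{theorem}
Main Results \ref{mr1} and \ref{mr2} hold for these spaces, provided that in Definition \ref{def:painted} we allow $\Delta$ to be any non-empty convex set that is closed in $U$.
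\end{theorem}

\begin{proof}
Let $\ell\colon U\to[0,\infty)$ be smooth and proper. Theorem \ref{thm:smoothing} applies to the compact sets $\Delta\cap\ell^{-1}[i,i+1]$ and $\Delta\cap\ell^{-1}(i)$. The gluing in its proof, carried out for each integer $i$, turns an admissible map into a smooth one over all of $\Delta$. Theorem \ref{thm:lift} then gives uniqueness.

For existence, exhaust $\Delta$ by compact convex sets $K_i$, each contained in the interior of the next relative to $\Delta$. The proof of Theorem \ref{thm:exist} gives a realization $M_i$ near $K_i$. By Corollary \ref{cor:unique}, there is an isomorphism $M_i\to M_{i+1}$ near $K_i$ that respects the markings up to homotopy. Cut off this homotopy by \eqref{eq:subst} and use it to change the marking of $M_{i+1}$, so that the markings agree near $K_i$. Doing so for $i=1,2,\dots$ in turn, we obtain the required space as the increasing union of the parts of the $M_i$ over the interiors of the $K_i$.
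\end{proof}

\end{document}
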